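\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=22mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\<{\langle}
\def\>{\rangle}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\M{\mathcal{M}}
\def\X{\mathcal{X}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\Rot{\mathsf{R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Energy conservation and absence of blow-up in stochastic wave maps with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

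\begin{abstract}
We consider wave maps from $\T^2$ and $\T^3$ into spheres, compact Lie groups and other homogeneous targets, and let a transport noise act on their angular momentum. The perturbation is linear and conserves the energy along every path. We prove that all smooth initial data generate global smooth solutions almost surely, however weak the noise is. Without noise, smooth solutions can blow up in both dimensions, and in dimension three the equation is energy-supercritical. We also show that the small-scale limit of the noise leads to a deterministic wave map system with spin diffusion, which is globally regular as well.
\end{abstract}

\section{Introduction}\label{sec-intro}

Fields with values in a curved space occur in many parts of physics. The pion field of the nonlinear $\sigma$-model, the order parameter of an antiferromagnet and cosmological textures are examples. Their basic evolution law is the wave map equation, which for a compact submanifold $\M\subset\R^m$ reads
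\begin{equation}\label{eq-WM}
u(t,x)\in\M,\qquad \partial_t^2u-\Delta u\perp T_u\M .
\end{equation}
The conserved energy is critical in two space dimensions and supercritical in three, and in both cases smooth solutions can become singular. One is thus led to ask whether the singularities survive random fluctuations of the medium.

Let us recall what is known. For $\M=\Sp^3$ in dimension three, Shatah \cite{Sha88} constructed a self-similar singularity. Turok and Spergel \cite{TS90} found it in the closed form
\begin{equation}\label{eq-Shatah}
u(t,x)=\frac{\big(2(t_*-t)x,\ (t_*-t)^2-|x|^2\big)}{(t_*-t)^2+|x|^2},
\end{equation}
and it is stable under corotational perturbations \cite{Don11,CDX16}. In dimension two, solutions of small energy are regular \cite{Tao01,ST10}, while large solutions into $\Sp^2$ can blow up \cite{KST08,RS10,RR12}. On the stochastic side, Brze\'zniak and Ondrej\'at obtained global strong solutions in dimension one \cite{BO07}, and weak martingale solutions for homogeneous targets in every dimension \cite{BO13}. Glogi\'c, Hofmanov\'a and Luongo \cite{GHL25} showed that, in supercritical dimensions, a nondegenerate corotational additive noise produces blow-up with positive probability from arbitrary corotational data. As far as we know, it has remained open whether some noise makes wave maps globally regular for large data in a dimension $d\geq2$.

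In this work we answer this question for $d=2,3$, with a noise that neither injects nor removes energy. We use the formulation of \eqref{eq-WM} by conservation laws, see \cite{Sha88,Hel91,Fre96}. Suppose that $\Gamma_1,\dots,\Gamma_r$ are skew-symmetric $m\times m$ matrices with
\begin{equation}\label{eq-frame}
\sum_{a=1}^r(\Gamma_ay)\otimes(\Gamma_ay)=P(y),\qquad y\in\M,
\end{equation}
where $P(y)$ is the orthogonal projection onto $T_y\M$. Then each $\Gamma_ay$ is tangent to $\M$. For a wave map $u$, the angular momenta $\ell^a=\partial_tu\cdot\Gamma_au$ and their currents $J^a_j=\partial_ju\cdot\Gamma_au$ satisfy $\partial_tu=\sum_a\ell^a\Gamma_au$ and $\partial_t\ell^a=\dv J^a$. We let a random velocity field advect the angular momenta:
\begin{equation}\label{eq-Strat}
\partial_tu=\sum_a\ell^a\Gamma_au,\qquad d\ell^a=\dv J^a\,dt+\sum_k\sigma_k\cdot\nabla\ell^a\circ dB^k_t .
\end{equation}
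Here the $B^k$ are independent Brownian motions, the $\sigma_k$ are divergence-free vector fields on $\T^d=\R^d/\Z^d$, and $\circ$ denotes Stratonovich integration.

The regularizing effect of transport noise was established for linear equations by Flandoli, Gubinelli and Priola \cite{FGP10}. They also pointed out an obstruction for nonlinear ones: a spatially constant noise acting on all the unknowns only translates the solution. Much of the later progress rests on Galeati's scaling limit \cite{Gal20}, in which the It\^o correction becomes a true dissipation. This gives long or infinite lifespans with high probability, for suitably strong noise on small scales; see \cite{FL21,Agr26} for the Navier--Stokes equations and \cite{JR26} for a nonlocal variant covering the Euler equations. Almost sure results are available for superlinear noise that does not conserve the energy, as in \cite{BMX23}.

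Our starting point is a paper of Liu and Luo \cite{LL25} on scalar wave equations with Lipschitz nonlinearity. They observed that transport noise acting on the velocity alone has the It\^o correction $\kappa\Delta\partial_tu$, whereas the displacement, being of finite variation, creates no correction. In the scaling limit they obtained a strongly damped wave equation. We use this asymmetry for a \emph{fixed} noise. The term $\kappa\Delta\ell$ then dissipates nothing, but it still yields a space-time estimate with parabolic scaling. For that scaling the energy is subcritical when $d\leq3$.

We end this part with some notation. Repeated indices $a,j$ are summed. The brackets $\<\cdot,\cdot\>$ denote the $L^2$ inner product, and $H^\nu$, $W^{\nu,p}$ are the Sobolev spaces on $\T^d$. For $x\in\T^d$, $|x|$ is the distance to the origin. The constants in $\lesssim$ may depend on $\M$, the $\Gamma_a$, the noise, the initial data, the time horizon $T$ and the Sobolev index, but they are never random. We work on a filtered probability space satisfying the usual conditions.

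\subsection{Well-posedness}

The following hypotheses are in force throughout the paper.

\begin{assumption}\label{asp-1}
(A1) The vector fields $\sigma_k$ are smooth, divergence-free and finite in number, and for some $\kappa>0$,
$$\sum_k\sigma_k(x)\otimes\sigma_k(x)=2\kappa I_d,\qquad x\in\T^d.$$
(A2) $\M\subset\R^m$ is a compact submanifold without boundary, and \eqref{eq-frame} holds for some skew-symmetric matrices $\Gamma_1,\dots,\Gamma_r$.
\end{assumption}

Spheres, compact Lie groups and complex Grassmannians satisfy (A2), see Example \ref{eg-target}. By (A1) we have $\sum_k(\sigma_k\cdot\nabla)^2=2\kappa\Delta$. Writing $L=\ell^a\Gamma_a$, the It\^o form of \eqref{eq-Strat} is therefore
\begin{equation}\label{eq-SWM}\tag{SWM}
\left\{\begin{aligned}
&\partial_tu=Lu,\\
&d\ell=(\dv J+\kappa\Delta\ell)\,dt+\sum_k\sigma_k\cdot\nabla\ell\,dB_t^k,\qquad J^a_j=\partial_ju\cdot\Gamma_au,\\
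&(u(0),\ell(0))=(u_0,\ell_0).
\end{aligned}\right.
\end{equation}
Wave map data $(u_0,u_1)$ correspond to $\ell_0^a=u_1\cdot\Gamma_au_0$.

\begin{definition}\label{def-sol}
Let $\tau$ be the limit of an increasing sequence of stopping times $\tau_n<\tau$. A smooth solution on $[0,\tau)$ is an adapted process $(u,\ell)$, continuous on $[0,\tau)$ with values in $C^\infty(\T^d;\M\times\R^r)$, which satisfies \eqref{eq-SWM} in integral form on every $[0,\tau_n]$. It is global if $\tau=\infty$, $\P$-a.s.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm-main}
Let $d\in\{2,3\}$ and let Assumption \ref{asp-1} hold, with an arbitrary $\kappa>0$. For every $(u_0,\ell_0)\in C^\infty(\T^d;\M\times\R^r)$, system \eqref{eq-SWM} has a pathwise unique global smooth solution. Moreover, $\P$-a.s., the energy and the total angular momentum,
$$\mathcal E=\frac12\int_{\T^d}\big(|\ell|^2+|\nabla u|^2\big)\,dx\qquad\text{and}\qquad\int_{\T^d}\ell\,dx,$$
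are constant in time.
\end{theorem}

No smallness or symmetry is required. The statement is simplest for $\Sp^3$, regarded as the group of unit quaternions, with constant vector fields.

\begin{corollary}\label{coro-S3}
Let $d\in\{2,3\}$ and $\kappa>0$. For all smooth data $u_0:\T^d\to\Sp^3$ and $u_1\in T_{u_0}\Sp^3$, the equation
$$d(\partial_tu\,u^{-1})=\dv(\nabla u\,u^{-1})\,dt+\sqrt{2\kappa}\sum_{k=1}^d\partial_k(\partial_tu\,u^{-1})\circ dB_t^k$$
has a pathwise unique global smooth solution.
\end{corollary}

For $\kappa=0$ this equation is \eqref{eq-WM}, and the conclusion is false. Indeed, after rescaling, finite speed of propagation transfers to the torus both \eqref{eq-Shatah} and the singular solutions of \cite{RS10,RR12}, which take values in an equator of $\Sp^3$.

\begin{remark}\label{rmk-ideas}
The proof has two ingredients. The first is a pair of local smoothing estimates in the spirit of Morawetz \cite{Mor68}. The noise moves the energy $|\ell|^2$ and leaves the energy $|\nabla u|^2$ in place. Hence $|\ell|^2$ cannot stay long near a fixed point, and $|\nabla u|^2$ cannot stay long near a particle carried by the noise. Both facts follow from the local energy identity (Lemma \ref{lemma-smoothing}).

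The second is a pair of changes of unknown which remove the derivatives from the coupling between $\ell$ and $\nabla u$ (Lemma \ref{lemma-identities}). They are versions of the It\^o--Tanaka trick of \cite{FGP10}, and the first is a stochastic analogue of a transformation used in viscoelasticity \cite{Peg87}. Each leaves one quadratic term, which is controlled by one of the two smoothing estimates. The result is a linear inequality for $(\nabla u,\ell)$ in $L^4$, a subcritical space.
\end{remark}

\begin{remark}\label{rmk-scope}
If $r=\dim\M$, as for Lie groups, then $\ell$ is the velocity written in an orthonormal frame, and \eqref{eq-SWM} is a closed second-order equation for $u$. If $r>\dim\M$, as for $\Sp^2$, the noise also creates components of $\ell$ in the kernel of $\ell\mapsto Lu$, which are part of the state. We do not treat targets without symmetries or dimensions $d\geq4$, and our bounds are not uniform as $\kappa\to0$.
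\end{remark}

\subsection{Scaling limit}

We next send the correlation length of the noise to zero, in the regime considered in \cite{LL25}.

\begin{assumption}\label{asp-2}
For each $N\geq1$ the fields $\{\sigma_k^N\}_k$ satisfy (A1) with the same $\kappa$. Their covariance has the form $\sum_k\sigma^N_k(x)\otimes\sigma_k^N(y)=Q^N(x-y)$, and $\|Q^N\|_{L^1}\to0$ as $N\to\infty$.
\end{assumption}

Let $(u^N,\ell^N)$ be the corresponding solutions of \eqref{eq-SWM}, all with the same smooth data. The limit system is
\begin{equation}\label{eq-limit}
\partial_t\bar u=\bar L\bar u,\qquad\partial_t\bar\ell=\dv\bar J+\kappa\Delta\bar\ell,\qquad(\bar u(0),\bar\ell(0))=(u_0,\ell_0),
\end{equation}
where $\bar L,\bar J$ are formed from $(\bar u,\bar\ell)$. For $\M=\Sp^2$, the term $\kappa\Delta\bar\ell$ is the spin diffusion that appears in the hydrodynamics of antiferromagnets \cite{HH69}.

\begin{theorem}\label{thm-limit}
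Let $d\in\{2,3\}$. For every smooth initial datum, \eqref{eq-limit} has a unique global smooth solution. Under Assumption \ref{asp-2}, for all $T>0$ and $\gamma\in(0,1)$,
$$\lim_{N\to\infty}\E\Big[\|u^N-\bar u\|^2_{C([0,T];H^{1-\gamma})}+\|\ell^N-\bar\ell\|^2_{C([0,T];H^{-\gamma})}\Big]=0.$$
\end{theorem}

\subsection{Organization of the paper}

Section \ref{sec-prelim} contains examples and two auxiliary lemmas. In Section \ref{sec-local} we construct maximal smooth solutions. Section \ref{sec-global} shows that they are global, which proves Theorem \ref{thm-main}. Theorem \ref{thm-limit} is proved in Section \ref{sec-limit}.

\section{Preliminaries}\label{sec-prelim}

We begin with examples of admissible targets and noises.

\begin{example}\label{eg-target}
(i) For $\Sp^{m-1}$, take the matrices $e_p\otimes e_q-e_q\otimes e_p$ with $p<q$. Then \eqref{eq-frame} is Lagrange's identity $\sum_{p<q}(y_qz_p-y_pz_q)^2=|y|^2|z|^2-(y\cdot z)^2$.

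(ii) For a compact group of orthogonal matrices with the Frobenius metric, let $\Gamma_a$ be left multiplication by the elements of an orthonormal basis of its Lie algebra. Then $\{\Gamma_ay\}_a$ is an orthonormal basis of $T_y\M$. The same holds on $\Sp^3$ for left multiplication by the three imaginary units. In both cases $\ell$ and $J$ are the components of $\partial_tu\,u^{-1}$ and $\nabla u\,u^{-1}$.

(iii) For the Hermitian projections of a given rank, take $\Gamma_ay=[\mathfrak t_a,y]$, where $\{\mathfrak t_a\}$ is an orthonormal basis of the skew-Hermitian matrices. For Hermitian $z$ one has $\sum_a(\Gamma_ay\cdot z)^2=|[y,z]|^2=|P(y)z|^2$.
\end{example}

\begin{example}\label{eg-noise}
The constant fields $\sigma_k=\sqrt{2\kappa}\,e_k$, $1\leq k\leq d$, satisfy (A1). For Assumption \ref{asp-2}, take $c_Nb\cos(2\pi q\cdot x)$ and $c_Nb\sin(2\pi q\cdot x)$, where $q\in\Z^d$, $0<|q|\leq N$, and $b$ runs through an orthonormal basis of $q^\perp$. By the symmetries of the lattice, (A1) holds for some $c_N\asymp N^{-d/2}$. Parseval's identity gives $\|Q^N\|_{L^1}\leq\|Q^N\|_{L^2}\lesssim N^{-d/2}$.
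\end{example}

Let $\varphi_t$ be the stochastic flow of
$$d\varphi_t(x)=-\sum_k\sigma_k(\varphi_t(x))\circ dB^k_t,\qquad\varphi_0(x)=x.$$
By (A1) we have $\sum_k\sigma_k\cdot\nabla\sigma_k=0$, so the integral may be read in the It\^o sense, and the generator is $\kappa\Delta$. Almost surely, the maps $\varphi_t$ are smooth volume-preserving diffeomorphisms, and $t\mapsto\varphi_t^{\pm1}$ is continuous in $C^\infty$; see \cite[Chapter 4]{Kun90}. In particular,
$$\Lambda_\nu(t):=\sup_{s\leq t}\big(\|\nabla\varphi_s\|_{C^\nu}+\|\nabla\varphi_s^{-1}\|_{C^\nu}\big)$$
is finite, continuous and adapted.

Set $G=(I-\Delta)^{-1}$, so that $G\Delta=G-I$. This operator maps $W^{\nu,p}$ boundedly into $W^{\nu+2,p}$ for $\nu\in\Z$ and $1<p<\infty$. For a finite measure or a nonnegative function $\mu$ on $\T^3$, write
$$\I_\beta\mu(x)=\int_{\T^3}|x-y|^{-\beta}\,\mu(dy).$$
The kernel of $\nabla G$ on $\T^3$ is bounded by $C|x|^{-2}$. Together with the Cauchy--Schwarz inequality, this gives
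\begin{equation}\label{eq-kernel}
|\nabla G f|\lesssim\I_2|f|,\qquad\I_2\big(|f||g|\big)\leq\big(\I_{5/4}|f|^2\big)^{1/2}\big(\I_{11/4}|g|^2\big)^{1/2}.
\end{equation}
Since $11/4<3$, the operator $\I_{11/4}$ is bounded on every $L^p(\T^3)$, $1\leq p\leq\infty$.

\begin{lemma}\label{lemma-potential}
For every finite measure $\mu$ on $\T^3$, one has $\sup_x\I_{5/4}\mu(x)\lesssim\|\I_{3/2}\mu\|_{L^{16}}$.
\end{lemma}

\begin{proof}
Let $D$ be the ball of centre $x$ and radius $\rho\leq1$. For $z\in D$ we have $\mu(D)\leq(2\rho)^{3/2}\I_{3/2}\mu(z)$. Averaging over $z\in D$ and using H\"older's inequality, we get $\mu(D)\lesssim\rho^{21/16}\|\I_{3/2}\mu\|_{L^{16}}$. As $21/16>5/4$, the claim follows by summing over dyadic radii.
\end{proof}

The last tool is a Gr\"onwall lemma with random coefficients.

\begin{lemma}\label{lemma-Gronwall}
Let $\tau_n,\tau$ be as in Definition \ref{def-sol}, let $T>0$, and let $\nu\geq0$ be an integer. Let $Y,\Xi\geq0$ and $Z_k\in W^{\nu,4}$ be continuous adapted processes on $[0,\tau)$, with $Y(0)$ and $\Xi(0)$ deterministic. Assume that $\Xi$ is nondecreasing and a.s. bounded on $[0,\tau\wedge T)$, and that on this interval
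$$Y(t)\leq\Xi(t)\bigg[1+\Big(\int_0^tY^2\,ds\Big)^{1/2}+\Big\|\sum_k\int_0^tZ_k\,dB^k\Big\|_{W^{\nu,4}}\bigg],\qquad\sum_k\|Z_k(t)\|_{W^{\nu,4}}\leq\Xi(t)\big(1+Y(t)\big).$$
Then $Y$ is a.s. bounded on $[0,\tau\wedge T)$.
\end{lemma}

\begin{proof}
Fix $\lambda>\Xi(0)$ and $n>Y(0)$. Let $\rho_n$ be the minimum of $\tau_n\wedge T$ and the first time at which $\Xi\geq\lambda$ or $Y\geq n$. Apply the Burkholder--Davis--Gundy inequality at each point $x$ to each derivative of order at most $\nu$, and integrate in $x$. This yields
$$\E\sup_{s\leq t\wedge\rho_n}\Big\|\sum_k\int_0^sZ_k\,dB^k\Big\|^4_{W^{\nu,4}}\lesssim\E\int_0^{t\wedge\rho_n}\sum_k\|Z_k\|^4_{W^{\nu,4}}\,ds.$$
Hence the finite function $y(t)=\E\sup_{s\leq t\wedge\rho_n}Y(s)^4$ satisfies $y(t)\leq C_\lambda(1+\int_0^ty\,ds)$, and $y(T)$ is bounded uniformly in $n$. On the event where $\Xi<\lambda$ throughout $[0,\tau\wedge T)$, we have $\rho_n\uparrow\tau\wedge T$. By monotone convergence, $Y$ is a.s. bounded there. Now let $\lambda\to\infty$.
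\end{proof}

\section{Local well-posedness for \eqref{eq-SWM}}\label{sec-local}

This section is an energy argument for $d=2,3$. As in \cite[Section 3]{LL25}, we show directly that the Galerkin approximations form a Cauchy sequence. For $U=(u,\ell)$ with values in $\R^m\times\R^r$, let $\X^\nu=H^{\nu+1}\times H^\nu$, with inner product $(\cdot,\cdot)_\nu$ and norm
$$\|U\|_{\X^\nu}^2=\|u\|_{L^2}^2+\sum_{|\alpha|\leq\nu}\big(\|\partial^\alpha\nabla u\|_{L^2}^2+\|\partial^\alpha\ell\|_{L^2}^2\big).$$
Define
$$\mathcal A_zU=\big(\ell^a\Gamma_az,\ (\Delta u\cdot\Gamma_az)_a\big),\quad\mathcal N(U)=\mathcal A_uU,\quad\mathcal DU=(0,\kappa\Delta\ell),\quad\mathcal S_kU=(0,\sigma_k\cdot\nabla\ell).$$
Skew-symmetry gives $\dv J^a=\Delta u\cdot\Gamma_au$. Thus \eqref{eq-SWM} reads $dU=(\mathcal N(U)+\mathcal DU)\,dt+\sum_k\mathcal S_kU\,dB^k$.

\begin{lemma}\label{lemma-operators}
For integers $\nu\geq2$ and smooth $U,U'$, with constants independent of $U,U'$,
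\begin{gather}
\|\mathcal N(U)\|_{\X^\nu}\lesssim\|U\|_{\X^{\nu+1}}^2,\qquad(\mathcal N(U),U)_\nu\lesssim\|U\|_{\X^2}\|U\|_{\X^\nu}^2,\label{eq-tame}\\
(\mathcal N(U)-\mathcal N(U'),U-U')_2\lesssim\big(\|U\|_{\X^3}+\|U'\|_{\X^3}\big)\|U-U'\|_{\X^2}^2,\label{eq-diff}\\
2(\mathcal DU,U)_\nu+\sum_k\|\mathcal S_kU\|_{\X^\nu}^2\lesssim\|U\|_{\X^\nu}^2,\qquad|(\mathcal S_kU,U)_\nu|\lesssim\|U\|_{\X^\nu}^2.\label{eq-noise-est}
\end{gather}
\end{lemma}

\begin{proof}
Since $H^\nu$ is an algebra, $\|\mathcal A_zU\|_{\X^\nu}\lesssim\|z\|_{H^{\nu+1}}\|U\|_{\X^{\nu+1}}$. In $(\mathcal A_zU,U)_\nu$, the terms of top order with multi-index $\alpha$ add up to
$$\int\partial_j\big(\partial^\alpha\ell^a\,\partial^\alpha\partial_ju\big)\cdot\Gamma_az\,dx=-\int\partial^\alpha\ell^a\,\partial^\alpha\partial_ju\cdot\Gamma_a\partial_jz\,dx.$$
The other terms from the Leibniz rule contain products $\partial^\beta f\,\partial^{\beta'}\nabla z$, where $f$ is a component of $\ell$ or $\nabla u$ and $|\beta|+|\beta'|\leq\nu$. By the Gagliardo--Nirenberg inequality, their $L^2$ norms are at most $C(\|f\|_{H^\nu}\|\nabla z\|_{L^\infty}+\|f\|_{L^\infty}\|\nabla z\|_{H^\nu})$. Using $H^2\subset L^\infty$, we find
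$$(\mathcal A_zU,U)_\nu\lesssim\|z\|_{H^3}\|U\|_{\X^\nu}^2+\|z\|_{H^{\nu+1}}\|U\|_{\X^2}\|U\|_{\X^\nu}.$$
This proves \eqref{eq-tame}. It also proves \eqref{eq-diff}, because $\mathcal N(U)-\mathcal N(U')=\mathcal A_u(U-U')+\mathcal A_{u-u'}U'$.

Finally, put $D=\sum_{|\alpha|\leq\nu}(-1)^{|\alpha|}\partial^{2\alpha}$ and $S_k=\sigma_k\cdot\nabla$. The $S_k$ are skew-adjoint and $\sum_kS_k^2=2\kappa\Delta$. So the left-hand sides in \eqref{eq-noise-est} equal $\frac12\sum_k\<[[D,S_k],S_k]\ell,\ell\>$ and $\frac12|\<[D,S_k]\ell,\ell\>|$. Both commutators are differential operators of order at most $2\nu$.
\end{proof}

\begin{lemma}\label{lemma-local}
For every smooth initial datum there is a smooth solution $U=(u,\ell)$ on an interval $[0,\tau)$ such that
\begin{equation}\label{eq-alternative}
\sup_{t<\tau}\|U(t)\|_{\X^2}=\infty\qquad\P\text{-a.s. on }\{\tau<\infty\}.
\end{equation}
Two smooth solutions with the same datum coincide on their common interval of existence.
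\end{lemma}

\begin{proof}
Fix an integer $\lambda>\|U(0)\|_{\X^2}$ and a Lipschitz function $\chi:\R_+\to[0,1]$ equal to $1$ on $[0,\lambda]$ and to $0$ on $[2\lambda,\infty)$. Let $\Pi_n$ be the projection onto frequencies of size at most $n$. It is orthogonal in every $\X^\nu$. The finite-dimensional equation
$$dU_n=\big[\chi(\|U_n\|_{\X^2})\Pi_n\mathcal N(U_n)+\mathcal DU_n\big]dt+\sum_k\Pi_n\mathcal S_kU_n\,dB^k,\qquad U_n(0)=\Pi_nU(0),$$
has a global solution. It\^o's formula, \eqref{eq-tame}, \eqref{eq-noise-est} and the inequalities of Burkholder--Davis--Gundy and Gr\"onwall give
\begin{equation}\label{eq-Galerkin}
\sup_n\E\sup_{t\leq T}\|U_n(t)\|_{\X^\nu}^2<\infty,\qquad\nu\geq2.
\end{equation}

For $n'>n$, let $\delta=U_{n'}-U_n$, and let $\rho$ be the first time at which $\|U_n\|_{\X^4}+\|U_{n'}\|_{\X^4}\geq b$, where $b$ is large. Before time $\rho$, the errors $(\Pi_{n'}-\Pi_n)\mathcal N(U_n)$ and $(\Pi_{n'}-\Pi_n)\mathcal S_kU_n$ are at most $C_b/n$ in $\X^2$. The two cut-off factors differ by at most $C\|\delta\|_{\X^2}$. Hence \eqref{eq-diff} and \eqref{eq-noise-est} yield, on $[0,\rho]$,
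$$d\|\delta\|_{\X^2}^2\leq C_b\big(\|\delta\|_{\X^2}^2+n^{-1}\big)dt+dM,\qquad d[M]\leq C_b\|\delta\|_{\X^2}^2\big(\|\delta\|_{\X^2}^2+n^{-1}\big)dt,$$
for a martingale $M$. It follows that $\E\sup_{t\leq\rho\wedge T}\|\delta\|_{\X^2}^2\leq C_{b,T}/n$, while $\P(\rho<T)\leq C/b^2$ by \eqref{eq-Galerkin}. Thus $\{U_n\}$ is Cauchy in probability in $C([0,T];\X^2)$. By interpolation with \eqref{eq-Galerkin}, it is Cauchy in probability in every $C([0,T];\X^\nu)$. The limit $U^\lambda$ is a smooth solution of the equation with cut-off. The same difference estimate, now without projection errors, gives pathwise uniqueness, with or without cut-off.

Let $\tau_\lambda=\lambda\wedge\inf\{t:\|U^\lambda(t)\|_{\X^2}\geq\lambda\}$. By uniqueness and continuity, the times $\tau_\lambda$ increase strictly and the processes $U^\lambda$ are consistent on $[0,\tau_\lambda]$. They define a solution up to $\tau=\lim_\lambda\tau_\lambda$, which satisfies \eqref{eq-alternative}. For each $x$, the equation $\partial_tu=\ell^a\Gamma_au$ is an ordinary differential equation whose vector field is tangent to $\M$. Hence $u$ stays in $\M$.
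\end{proof}

The same proof applies when the $\mathcal S_k$ are replaced by zero, with or without the term $\mathcal D$. This gives the local theory for \eqref{eq-limit}. It also shows that, in the absence of noise, the solution of \eqref{eq-Strat} with wave map data is the wave map.

\section{Global regularity for \eqref{eq-SWM}}\label{sec-global}

In this section $d=3$, $T>0$ is fixed, and $(u,\ell)$ is any smooth solution on an interval $[0,\tau)$. All identities hold for $t<\tau$. Since $\M$ is compact, $u$ is bounded and $|J|\lesssim|\nabla u|$.

\subsection{Local smoothing}

Let $e=\frac12(|\ell|^2+|\nabla u|^2)$. As $L$ is skew-symmetric,
$$\partial_t\tfrac12|\nabla u|^2=\partial_ju\cdot\big(\partial_j\ell^a\,\Gamma_au+L\partial_ju\big)=J^a\cdot\nabla\ell^a.$$
Adding It\^o's formula for $\frac12|\ell|^2$ and using (A1), we obtain the local energy identity
\begin{equation}\label{eq-local-energy}
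de=\Big[\dv(\ell^aJ^a)+\frac\kappa2\Delta|\ell|^2\Big]dt+\frac12\sum_k\sigma_k\cdot\nabla|\ell|^2\,dB^k.
\end{equation}
Integration over $\T^3$ shows that $\mathcal E$ is conserved. In particular,
\begin{equation}\label{eq-energy}
\|\ell(t)\|_{L^2}+\|\nabla u(t)\|_{L^2}\lesssim1.
\end{equation}
We shall extract more from \eqref{eq-local-energy}. Define the continuous, nondecreasing, adapted process
$$\K(t)=\sup_{x\in\T^3}\int_0^t\Big[\big(\I_{5/4}|\ell(s)|^2\big)(x)+\big(\I_{5/4}|\nabla u(s)|^2\big)(\varphi_s(x))\Big]ds.$$

\begin{lemma}\label{lemma-smoothing}
Almost surely, $\K$ is bounded on $[0,\tau\wedge T)$.
\end{lemma}

\begin{proof}
We treat the two terms together. Fix $x\in\T^3$ and $\iota\in\{0,1\}$. Set $(X_t,f)=(x,\ell)$ if $\iota=0$, and $(X_t,f)=(\varphi_t(x),\nabla u)$ if $\iota=1$. Thus $dX=-\iota\sum_k\sigma_k(X)\,dB^k$.

\textbf{Step 1.} For $\eps\in(0,1)$, let $r_\eps(y)=(\eps^2+|y|^2)^{1/2}$ and $\phi_\eps=\eta\,r_\eps^{1/2}$. Here $\eta$ is smooth, equals $1$ for $|y|\leq1/8$ and vanishes for $|y|\geq1/4$. On $\R^3$ one has $\Delta r_\eps^{1/2}\geq\frac34r_\eps^{-3/2}$. Therefore, uniformly in $\eps$,
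\begin{equation}\label{eq-weight}
|\phi_\eps|\lesssim1,\quad|\nabla\phi_\eps|\lesssim r_\eps^{-1/2},\quad|\nabla^2\phi_\eps|\lesssim r_\eps^{-3/2},\quad\Delta\phi_\eps\geq\tfrac34r_\eps^{-3/2}-C.
\end{equation}
The process $\Phi_t(y)=\phi_\eps(y-X_t)$ satisfies $d\Phi=\iota\kappa\Delta\Phi\,dt+\iota\sum_k\sigma_k(X)\cdot\nabla\Phi\,dB^k$. Its covariation with \eqref{eq-local-energy}, integrated over $y$, is
$$-\frac\iota2\sum_k\int|\ell|^2\,\sigma_k(y)\otimes\sigma_k(X):\nabla^2\Phi\,dy\,dt.$$
Write $\zeta_k(y)=\sigma_k(y)-\iota\sigma_k(X)$. The product rule and (A1) now give
\begin{equation}\label{eq-Morawetz}
\begin{split}
d\int\Phi e\,dy&=\int\Big[-\ell^aJ^a\cdot\nabla\Phi+\frac14|\ell|^2\sum_k\zeta_k\otimes\zeta_k:\nabla^2\Phi+\frac{\iota\kappa}2|\nabla u|^2\Delta\Phi\Big]dy\,dt+dM,\\
dM&=\frac12\sum_k\int\big[\iota|\nabla u|^2\sigma_k(X)-|\ell|^2\zeta_k\big]\cdot\nabla\Phi\,dy\,dB^k.
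\end{split}
\end{equation}
If $\iota=0$, then $\sum_k\zeta_k\otimes\zeta_k=2\kappa I_3$. If $\iota=1$, then $|\zeta_k(y)|\lesssim|y-X|$, so the terms containing $\zeta_k$ are bounded, by \eqref{eq-weight} and \eqref{eq-energy}. In both cases the second-order terms in \eqref{eq-Morawetz} equal $\frac\kappa2\int|f|^2\Delta\Phi\,dy$, up to a bounded error.

Put $F_\eps(t)=\int|f(t,y)|^2r_\eps(y-X_t)^{-3/2}dy$. Since $r_\eps^{-1}\lesssim r_\eps^{-3/2}$, the Cauchy--Schwarz inequality and \eqref{eq-energy} give
$$\int\big(|\ell||\nabla u|+|f|^2\big)|\nabla\Phi|\,dy\lesssim F_\eps^{1/2}.$$
So the drift in \eqref{eq-Morawetz} is at least $\frac{3\kappa}8F_\eps-CF_\eps^{1/2}-C\geq\frac\kappa4F_\eps-C'$, and $d[M]\lesssim(1+F_\eps)\,dt$. Moreover $|\int\Phi e\,dy|\lesssim1$. For $\Theta=\int_0^{\tau_n\wedge T}F_\eps\,dt$ we conclude that
$$\Theta\lesssim1+|M_{\tau_n\wedge T}|,\qquad[M]_{\tau_n\wedge T}\lesssim1+\Theta.$$
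The Burkholder--Davis--Gundy inequality yields $\E\Theta^{16}\lesssim1+(\E\Theta^{16})^{1/2}$. As $\Theta\lesssim\eps^{-3/2}$, this moment is finite, and hence bounded uniformly in $x$, $\eps$ and $n$. Letting $\eps\to0$ and $n\to\infty$, we obtain by monotone convergence
\begin{equation}\label{eq-moment}
\sup_{x\in\T^3}\E\bigg(\int_0^{\tau\wedge T}\!\!\int_{\T^3}\frac{|f(s,y)|^2}{|y-X_s|^{3/2}}\,dy\,ds\bigg)^{16}<\infty.
\end{equation}

\textbf{Step 2.} We move the supremum inside. Consider the finite random measures
$$\mu_0(dy)=\Big(\int_0^{\tau\wedge T}|\ell(s,y)|^2ds\Big)dy,\qquad\mu_1(dy)=\Big(\int_0^{\tau\wedge T}|\nabla u(s,\varphi_s(y))|^2ds\Big)dy.$$
The flow preserves volume, and for $s\leq T$ it changes distances by a factor of at most $\Lambda_0(T)$. Therefore, for $\beta\in\{5/4,3/2\}$, the quantities
$$\I_\beta\mu_1(x)\qquad\text{and}\qquad\int_0^{\tau\wedge T}\big(\I_\beta|\nabla u(s)|^2\big)(\varphi_s(x))\,ds$$
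agree up to a factor $\Lambda_0(T)^{\beta}$, uniformly in $x$. By \eqref{eq-moment} and Fubini's theorem, $\I_{3/2}\mu_0$ and $\I_{3/2}\mu_1$ belong to $L^{16}$ almost surely. Lemma \ref{lemma-potential} shows that $\I_{5/4}\mu_0$ and $\I_{5/4}\mu_1$ are almost surely bounded, which is the assertion.
\end{proof}

\subsection{Estimates in $W^{\nu,4}$}

Let $\Rot(t,x)\in SO(m)$ solve $\partial_t\Rot=L\Rot$ with $\Rot(0)=I_m$. Then $u=\Rot u_0$. We introduce
$$A_j=\Rot^\top\partial_j\Rot,\qquad V_j=\partial_jGL,\qquad h^a=G\dv J^a,\qquad H=h^a\Gamma_a.$$
The processes $\Rot$, $A$, $J$ and $h$ are continuously differentiable in time, so they contribute no It\^o corrections.

\begin{lemma}\label{lemma-identities}
The following identities hold:
\begin{align}
d\big(\kappa A_j+\Rot^\top V_j\Rot\big)&=\Rot^\top\big([V_j,L]+\kappa V_j+\partial_jH\big)\Rot\,dt+\sum_k\Rot^\top\big(\partial_jG\dv(\sigma_kL)\big)\Rot\,dB^k,\label{eq-id1}\\
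d\big[(\kappa\ell+h)(t,\varphi_t)\big]&=(\partial_th+\kappa h)(t,\varphi_t)\,dt-\sum_k(\sigma_k\cdot\nabla h)(t,\varphi_t)\,dB^k,\label{eq-id2}\\
\partial_th^a&=(G-I)(Lu\cdot\Gamma_au)+2\,\partial_jG(\partial_ju\cdot\Gamma_aLu).\label{eq-id3}
\end{align}
\end{lemma}

\begin{proof}
Since $\partial_t\Rot^\top=-\Rot^\top L$, we have
$$\partial_tA_j=\Rot^\top(\partial_jL)\Rot,\qquad d(\Rot^\top V_j\Rot)=\Rot^\top\big(dV_j+[V_j,L]\,dt\big)\Rot.$$
Applying $\partial_jG$ to the equation for $\ell$ and using $G\Delta=G-I$, we get
$$dV_j=\big(\partial_jH+\kappa V_j-\kappa\partial_jL\big)dt+\sum_k\partial_jG\dv(\sigma_kL)\,dB^k.$$
The term $-\kappa\partial_jL$, which comes from the It\^o correction, cancels $\kappa\partial_tA_j$. This proves \eqref{eq-id1}.

The It\^o--Wentzell formula \cite[Section 3.3]{Kun90} gives
$$d[\ell(t,\varphi_t)]=(\dv J)(t,\varphi_t)\,dt,\qquad d[h(t,\varphi_t)]=(\partial_th+\kappa\Delta h)(t,\varphi_t)\,dt-\sum_k(\sigma_k\cdot\nabla h)(t,\varphi_t)\,dB^k.$$
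As $\Delta h=h-\dv J$, we obtain \eqref{eq-id2}. Finally, with $v=\partial_tu=Lu$, skew-symmetry yields
$$\partial_tJ^a_j=\partial_jv\cdot\Gamma_au+\partial_ju\cdot\Gamma_av=\partial_j(v\cdot\Gamma_au)+2\,\partial_ju\cdot\Gamma_av.$$
Applying $G\partial_j$ and summing over $j$ gives \eqref{eq-id3}.
\end{proof}

For $\nu\geq0$, set
$$Y_\nu(t)=\|\Rot(t)\|_{W^{\nu+1,4}}+\|\ell(t)\|_{W^{\nu,4}}.$$
Since $u_0$ is smooth, $\|u\|_{W^{\nu+1,4}}\lesssim Y_\nu$. Let $Z_k$ be the collection of the coefficients of $dB^k$ in \eqref{eq-id1} and \eqref{eq-id2}. The next lemma is the central estimate.

\begin{lemma}\label{lemma-L4}
Almost surely, $Y_0$ is bounded on $[0,\tau\wedge T)$.
\end{lemma}

\begin{proof}
We estimate the integrated forms of \eqref{eq-id1} and \eqref{eq-id2} in $L^4$. Multiplication by $\Rot$ or $\Rot^\top$ and composition with $\varphi_t$ preserve this norm; in particular $\|A_j\|_{L^4}=\|\partial_j\Rot\|_{L^4}$. By $H^1\subset L^4$ and \eqref{eq-energy},
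$$\|V\|_{L^4}+\|h\|_{L^4}\lesssim\|\ell\|_{L^2}+\|J\|_{L^2}\lesssim1.$$
The mapping properties of $G$ give
$$\|\nabla h\|_{L^4}+\|(G-I)(Lu\cdot\Gamma_au)\|_{L^4}+\sum_k\|Z_k\|_{L^4}\lesssim\|\nabla u\|_{L^4}+\|\ell\|_{L^4}\lesssim Y_0.$$
Only two terms remain: $[V_j,L]$ in \eqref{eq-id1}, and the last term of \eqref{eq-id3}.

The first is integrated in time at a fixed point. By \eqref{eq-kernel} with $g=1$ we have $|V|^2\lesssim\I_{5/4}|\ell|^2$, so $\sup_x\int_0^t|V(s,x)|^2ds\lesssim\K(t)$. The inequalities of Cauchy--Schwarz and Minkowski then give
$$\Big\|\int_0^t|V||\ell|\,ds\Big\|_{L^4}\lesssim\K(t)^{1/2}\Big\|\int_0^t|\ell|^2ds\Big\|_{L^2}^{1/2}\leq\K(t)^{1/2}\Big(\int_0^t\|\ell\|_{L^4}^2\,ds\Big)^{1/2}.$$

The second is integrated along the flow. By \eqref{eq-kernel} it is bounded pointwise by $C\,\I_2(|\nabla u||\ell|)$, and
$$\int_0^t\I_2\big(|\nabla u||\ell|\big)(s,\varphi_s(x))\,ds\leq\K(t)^{1/2}\Big(\int_0^t\big(\I_{11/4}|\ell|^2\big)(s,\varphi_s(x))\,ds\Big)^{1/2}.$$
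Since $\varphi_s$ preserves volume and $\I_{11/4}$ is bounded on $L^2$, the $L^4$ norm of the right-hand side is again at most $C\K(t)^{1/2}(\int_0^t\|\ell\|_{L^4}^2ds)^{1/2}$.

Collecting these bounds, we arrive at
$$Y_0(t)\lesssim1+\big(1+\K(t)^{1/2}\big)\Big(\int_0^tY_0^2\,ds\Big)^{1/2}+\Big\|\sum_k\int_0^tZ_k\,dB^k\Big\|_{L^4}.$$
By Lemma \ref{lemma-smoothing}, we may apply Lemma \ref{lemma-Gronwall} with $\Xi=C(1+\K^{1/2})$.
\end{proof}

The same identities propagate higher regularity.

\begin{lemma}\label{lemma-higher}
For every $\nu\geq1$, almost surely, $Y_\nu$ is bounded on $[0,\tau\wedge T)$.
\end{lemma}

\begin{proof}
We argue by induction, starting from Lemma \ref{lemma-L4}. The process
$$\Xi_0(t)=1+\Lambda_\nu(t)+\sup_{s\leq t}Y_{\nu-1}(s)$$
is then a.s. bounded on $[0,\tau\wedge T)$. Within this proof, $\|\cdot\|_\nu$ denotes the norm of $W^{\nu,4}$, and $\preceq$ denotes an inequality up to a factor $C\,\Xi_0(t)^c$ with deterministic $C,c$.

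Because $4>3$, the space $W^{\nu,4}$ is an algebra, and multiplication by its elements is bounded on $W^{\nu-1,4}$. We have $\|\Rot\|_\nu+\|u\|_\nu+\|\ell\|_{\nu-1}\preceq1$. Hence multiplication by $\Rot$ or $\Rot^\top$ and composition with $\varphi_t^{\pm1}$ have norm $\preceq1$ on $W^{\nu,4}$. From $\partial_j\Rot=\Rot A_j$ we get $\|\Rot\|_{\nu+1}\preceq1+\|A\|_\nu$. Furthermore,
\begin{gather*}
\|V\|_\nu+\|h\|_\nu\lesssim\|\ell\|_{\nu-1}+\|\nabla u\|_{\nu-1}\|u\|_\nu\preceq1,\\
\|\nabla h\|_\nu\lesssim\|J\|_\nu\lesssim\|u\|_{\nu+1}\|u\|_\nu\preceq Y_\nu,\\
\|[V_j,L]\|_\nu+\|\partial_jG\dv(\sigma_kL)\|_\nu\preceq\|\ell\|_\nu\leq Y_\nu,\\
\|\partial_th\|_\nu\lesssim\|\ell\|_\nu\|u\|_\nu^2+\|\nabla u\|_{\nu-1}\|\ell\|_\nu\|u\|_\nu\preceq Y_\nu,
\end{gather*}
where the last line uses \eqref{eq-id3}. Thus $\sum_k\|Z_k\|_\nu\preceq Y_\nu$, and \eqref{eq-id1}--\eqref{eq-id2} yield
$$Y_\nu(t)\preceq1+\int_0^tY_\nu\,ds+\Big\|\sum_k\int_0^tZ_k\,dB^k\Big\|_\nu.$$
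Lemma \ref{lemma-Gronwall} with $\Xi=C\,\Xi_0^c$ completes the induction.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{coro-S3}]
Let $U=(u,\ell)$ be the solution on $[0,\tau)$ given by Lemma \ref{lemma-local}. Suppose first that $d=3$. Since $\|U\|_{\X^2}\lesssim Y_2$, Lemma \ref{lemma-higher} shows that $\|U\|_{\X^2}$ is a.s. bounded on $[0,\tau\wedge T)$. By \eqref{eq-alternative}, $\P(\tau\leq T)=0$. As $T$ is arbitrary, the solution is global.

If $d=2$, regard $U$ as a function on $\T^3$ that does not depend on $x_3$. It solves the three-dimensional system with the fields $(\sigma_k,0)$ and one more field $\sqrt{2\kappa}\,e_3$, driven by an independent Brownian motion on an enlarged probability space. These fields satisfy (A1), so the same argument applies.

Uniqueness is contained in Lemma \ref{lemma-local}. The conservation laws follow by integrating \eqref{eq-local-energy} and the equation for $\ell$ over the torus. The corollary is the case of Example \ref{eg-target}(ii) with the constant fields of Example \ref{eg-noise}.
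\end{proof}

\section{Scaling limit for \eqref{eq-SWM}}\label{sec-limit}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
We prove global regularity for \eqref{eq-limit}, then weak-strong uniqueness, and finally convergence.

\textbf{Step 1.} By the observation at the end of Section \ref{sec-local}, \eqref{eq-limit} has a unique maximal smooth solution, which satisfies \eqref{eq-alternative}. We omit the bars in this step and work on a bounded part of its interval of existence. The energy now obeys $\frac d{dt}\mathcal E+\kappa\|\nabla\ell\|_{L^2}^2=0$, so $\ell$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$. Identity \eqref{eq-id1} holds without the stochastic integral. Since $\|V\|_{L^\infty}\lesssim\|\ell\|_{L^4}\lesssim\|\ell\|_{H^1}$, it gives
$$\|\nabla\Rot(t)\|_{L^4}\lesssim1+\int_0^t\big(\|\ell\|_{H^1}^2+\|\nabla\Rot\|_{L^4}\big)ds.$$
So $\nabla\Rot$ and $J$ are bounded in $L^4$. Duhamel's formula for the heat equation yields
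\begin{equation}\label{eq-Duhamel}
\|\ell(t)\|_{W^{\nu,4}}\lesssim1+\int_0^t(t-s)^{-1/2}\|J(s)\|_{W^{\nu,4}}\,ds,\qquad\nu\geq0.
\end{equation}
Hence $Y_0$ is bounded. If $Y_{\nu-1}$ is bounded, the estimates in the proof of Lemma \ref{lemma-higher} give $\|J\|_{W^{\nu,4}}\lesssim Y_\nu$ and $\|\Rot(t)\|_{W^{\nu+1,4}}\lesssim1+\int_0^tY_\nu\,ds$. With \eqref{eq-Duhamel}, we get $Y_\nu(t)\lesssim1+\int_0^t(t-s)^{-1/2}Y_\nu(s)\,ds$. The singular Gr\"onwall inequality bounds $Y_\nu$. Taking $\nu=2$ shows that the solution is global.

\textbf{Step 2.} Let $(u,\ell)\in L^\infty([0,T];H^1\times L^2)$, with $u\in\M$ a.e., be a distributional solution of \eqref{eq-limit} with the same data. Put $w=u-\bar u$, $z=\ell-\bar\ell$ and $Z=z^a\Gamma_a$. The function $z$ solves the heat equation with zero datum and source $\dv(J-\bar J)$. Since $u$ and $\nabla\bar u$ are bounded, $|J-\bar J|\lesssim|w|+|\nabla w|$. Therefore
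\begin{equation}\label{eq-z}
\int_0^t\|z\|_{H^1}^2\,ds\lesssim\int_0^t\|w\|_{H^1}^2\,ds.
\end{equation}
In particular $\ell\in L^2_tH^1_x$, and we may differentiate the equation for $w$:
$$\partial_tw=Lw+Z\bar u,\qquad\partial_t\partial_jw=L\partial_jw+(\partial_jZ)u+(\partial_j\bar L)w+Z\partial_j\bar u.$$
All terms on the right are integrable in $(t,x)$. For a.e. $x$, these are thus linear ordinary differential equations with the skew-symmetric coefficient $L$ and zero initial values. Consequently
$$|w(t,x)|+|\nabla w(t,x)|\lesssim\int_0^t\big(|z|+|\nabla z|\big)(s,x)\,ds.$$
Together with \eqref{eq-z} and Gr\"onwall's lemma, this gives $w=0$ and $z=0$.

\textbf{Step 3.} By energy conservation, $(u^N,\ell^N)$ is bounded in $L^\infty([0,T];H^1\times L^2)$ and $\partial_tu^N$ is bounded in $L^\infty([0,T];L^2)$, by a deterministic constant independent of $N$. For $\phi\in C^\infty(\T^d)$, let $M^N(\phi)$ be the martingale part of $\<\ell^N,\phi\>$. As in \cite{LL25}, Doob's inequality and Young's convolution inequality give
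$$\E\sup_{t\leq T}|M_t^N(\phi)|^2\leq CT\,\mathcal E\,\|\nabla\phi\|_{L^\infty}^2\|Q^N\|_{L^1}\longrightarrow0.$$
Every subsequence thus has a further subsequence along which, almost surely, $M^N(\phi)\to0$ uniformly on $[0,T]$ for all Fourier modes $\phi$. Fix such a sample.

Each Fourier coefficient of $\ell^N$ is the sum of a uniformly Lipschitz function of time and a term tending to zero. By the Arzel\`a--Ascoli theorem, $(u^N,\ell^N)$ is relatively compact in $C([0,T];H^{1-\gamma}\times H^{-\gamma})$. Along a convergent subsequence, $u^N$ converges strongly in $L^2_{t,x}$, while $\nabla u^N$ and $\ell^N$ converge weakly. So the products $L^Nu^N$ and $J^N$ converge in distributions, and the limit is a solution of the kind considered in Step 2. It must equal $(\bar u,\bar\ell)$. We have shown that every subsequence has a further subsequence converging almost surely to $(\bar u,\bar\ell)$. Bounded convergence finishes the proof.
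\end{proof}

\end{document}
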